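\documentclass{amsart}
\usepackage{amssymb,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\lVert #1\rVert}
\def\T{\mathbb{T}}
\def\DD{\mathcal{D}}
\def\cA{\mathcal{A}}
\def\cO{\mathcal{O}}
\def\cT{\mathcal{T}}
\def\dd{\,\mathrm{d}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The Brown--Shields conjecture]{The Brown--Shields conjecture:
a counterexample and the range of validity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A function in the Dirichlet space is cyclic if its polynomial multiples are
dense. The Brown--Shields conjecture asserts that this happens exactly when the
function is outer and its boundary zero set has logarithmic capacity zero. We
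disprove the conjecture, with a function that is smooth up to the boundary. We
also find what has to be added to make it true. Among outer functions $f$ for
which the primitive of $\log^+(1/|f|)$ has a given modulus of continuity, the
conjecture holds if and only if that modulus is of H\"older type. In particular
it holds whenever $\log|f|\in L^p$ for some $p>1$.
\end{abstract}

\maketitle

\section{Introduction}

In 1949 A. Beurling \cite{Be49} proved that the polynomial multiples of a
function are dense in the Hardy space $H^2$ exactly when the function is outer.
He had shown in 1940 \cite{Be40} that a holomorphic function with finite
Dirichlet integral has radial limits outside a set of logarithmic capacity zero.
These two theorems meet in the cyclicity problem for the Dirichlet space. For
$0<\alpha\le1$, let $\DD_\alpha$ consist of the holomorphic functions on the unit
disc with
\[
\norm{f}_\alpha^2:=\sum_{n\ge0}(1+n)^\alpha|\widehat f(n)|^2<\infty .
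\]
This is the holomorphic half of $H^{\alpha/2}(\T)$, the form domain of the
symmetric $\alpha$-stable process on the circle, and $\DD:=\DD_1$ is the
Dirichlet space. We call $f$ cyclic in $\DD_\alpha$ if its polynomial multiples
are dense there, or equivalently if they approximate the constant $1$. When no
space is named, $\DD$ is meant. Let $Z(f)$ be the set of points of $\T$ at which
$f$ has radial limit zero.

L. Brown and A. Shields \cite{BS} proved in 1984 that a cyclic function is outer
and that $Z(f)$ has logarithmic capacity zero. This leads to three questions, of
which the first is known as the Brown--Shields conjecture.
\begin{enumerate}
\item Is every outer $f\in\DD$ cyclic if $Z(f)$ has capacity zero?
\item Does the zero set of an outer function determine whether it is cyclic?
\item For which classes of outer functions is the capacity criterion valid?
\end{enumerate}

Earlier work supports the conjecture; see \cite[Chapter 9]{EKMR} for an account.
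Brown and Cohn \cite{BC} constructed, for every closed set of capacity zero, a
cyclic function that is continuous on the closed disc and vanishes on that set.
Hedenmalm and Shields \cite{HS}, and then Richter and Sundberg \cite{RS94},
showed that an outer $f\in\DD$ is cyclic if the set
$E=\{\zeta:\liminf_{z\to\zeta}|f(z)|=0\}$ is countable. El-Fallah, Kellay and
Ransford reached uncountable sets. In \cite{EKR06} they assume that the capacity
of the $t$-neighbourhood of $E$ decays fast enough. In \cite{EKR09} they assume
that its length $\ell(t)$ satisfies
\begin{equation}\label{ekr}
\ell(t)=O(t^\mu)\ \text{ for some }\mu>0,\qquad
\int_0^1\frac{\mathrm{d}t}{\ell(t)}=\infty .
\end{equation}
The spaces $\DD_\alpha$ are treated in \cite{EKR10}. The hypotheses used for
$\DD$ are all strictly stronger than capacity zero. To our knowledge the
conjecture had not been decided even for smooth functions.

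Our first result answers questions (1) and (2) in the negative (see
Remark \ref{samezeros} for the latter), and also rules out the analogous
conjecture in each $\DD_\alpha$.

\begin{theorem}\label{counter}
Let $h$ be an increasing function on $(0,1]$ with $h(0+)=0$. There is an outer
function $f$, of class $C^\infty$ on the closed disc, such that $Z(f)$ has
logarithmic capacity zero and Hausdorff $h$-measure zero, and yet $f$ is not
cyclic in $\DD_\alpha$ for any $\alpha\in(0,1]$.
\end{theorem}

The failure is caused by the concentration of $\log|f|$ on short arcs, and we can
say exactly how much concentration it takes. Call $\omega:(0,1]\to(0,\infty)$ a
modulus if $\omega$ is nondecreasing, $\omega(t)/t$ is nonincreasing and
$\omega(t)\ge t\log(e/t)$. The last condition leaves room for a simple boundary
zero. Let $\cO_\omega$ be the set of outer functions $f\in\DD$ with
\[
\sup_{J\text{ an arc}}\ \frac1{\omega(|J|)}\int_J\log^+\frac1{|f|}\dd x<\infty .
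\]
The choice $\omega\equiv1$ gives all outer functions in $\DD$.

\begin{theorem}\label{sharp}
Let $\omega$ be a modulus. Every $f\in\cO_\omega$ whose zero set $Z(f)$ has
logarithmic capacity zero is cyclic if and only if $\omega(t)=O(t^\gamma)$ for
some $\gamma>0$.
\end{theorem}

By H\"older's inequality, the conjecture therefore holds for every outer
$f\in\DD$ with $\log|f|\in L^p(\T)$ for some $p>1$, while it fails for $p=1$.
Neither continuity of $f$ nor regularity of $Z(f)$ is needed here. One may also
place the extra hypothesis on the zero set instead of the function.

\begin{theorem}\label{sets}
Let $E\subset\T$ be a nonempty closed set of logarithmic capacity zero with
$\log\dist(\cdot,E)\in L^p(\T)$ for some $p>1$. If $f\in\DD$ is outer and $|f|$
is essentially bounded away from zero on $\T$ outside each neighbourhood of $E$,
then $f$ is cyclic. For $p=1$ this statement is false.
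\end{theorem}

This contains the theorem of \cite{EKR09}, since the first condition in
\eqref{ekr} gives the integrability for all finite $p$ and the second implies
capacity zero.

Our counterexample is partly inspired by the work of Qian, Ying and Zheng \cite{QYZ} on a real
counterpart of the problem. They consider closed subspaces of
$H^{\alpha/2}(\mathbb R)$ that are stable under contractions, where ours are
stable under multiplication by $z$. They obtain proper subspaces by putting all
the mass of a scale function on densely placed intervals that are short enough
to have small capacity \cite[Section 6]{QYZ}. Their density results rest on
erasing the excursions of a function, at the cost of a Hardy-type boundary term
\cite[Lemma 2.2]{QYZ}. Both devices have analogues for the measure $\log(1/|f|)\dd x$.
If this measure has enough mass on a fine net of very short arcs, then $f$ is
small on the whole arc carrying the net, so that arc has a large mass too.
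Iterating, smallness travels from arbitrarily fine scales to a fixed one, however
small the capacity is. Under a H\"older condition this chain can be cut by
erasing.

Some other ingredients have known precedents. The use of Jensen's inequality
against the Dirichlet integral goes back to Carleson's study of uniqueness sets
\cite{Ca52}. Changing the modulus of an outer function on a union of arcs is
Korenblum's method \cite{Ko}, developed for $\DD$ in \cite{EKR06,EKR09}.
Logarithmic capacity is compared with conductance on a tree in \cite{BP}, and the
enlargement of arcs from length $t$ to length $t^\gamma$ at a bounded cost in
capacity is used in \cite{ARSW}.

Section \ref{prelim} contains two lemmas, one on propagation and one on erasing.
Theorem \ref{counter} is proved in Section \ref{seccounter}, the two halves of
Theorem \ref{sharp} in Sections \ref{seconlyif} and \ref{secif}, and
Theorem \ref{sets} in Section \ref{secsets}.

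\subsection*{Notation}
We identify $\T$ with $\mathbb R/\mathbb Z$ through $x\mapsto e^{2\pi ix}$, so
that $|\T|=1$. We write $|x-y|$ for the distance in $\mathbb R/\mathbb Z$ and
identify functions in $H^2$ with their boundary values. The letter $C$ stands for
an absolute constant, which may change from line to line. Further,
\begin{itemize}
\item $[f]$ is the closure in $\DD$ of the polynomial multiples of $f$;
\item $D(f)=\sum_n n|\widehat f(n)|^2$ and
$\mathcal E(u)=\iint_{\T^2}|u(x)-u(y)|^2|x-y|^{-2}\dd x\dd y$;
\item dyadic arcs are half-open, the generation $n(I)$ of such an arc is given by
$|I|=2^{-n(I)}$, and $\widehat I$ is its parent;
\item $u_I$ is the mean of $u$ over $I$, and $d_E=\dist(\cdot,E)$;
\item a weight is a function $w\ge0$ in $L^2(\T)$ with $\log w\in L^1(\T)$, and
$O_w$ is the outer function with $|O_w|=w$ a.e. and $O_w(0)>0$.
\end{itemize}

\section{Two preliminary lemmas}\label{prelim}

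We use the following known results. The first three can be found in \cite{EKMR}.

\begin{enumerate}[(F1)]
\item (Douglas; Carleson \cite{Ca60}.) For $g\in H^2$, the quantities $D(g)$ and
$\mathcal E(g)$ are comparable. For a weight $w$,
\[
D(O_w)=\iint_{\T^2}\frac{(w(x)^2-w(y)^2)(\log w(x)-\log w(y))}
{|e^{2\pi ix}-e^{2\pi iy}|^2}\dd x\dd y .
\]
\item (\cite[Corollary 5.5]{RS91}.) If $f,g\in\DD$ and $|g|\le c|f|$ in the disc
for some constant $c$, then $g\in[f]$.
\item For open $\Omega\subset\T$ let
$\Cp(\Omega)=\inf\{\norm u_{L^2}^2+\mathcal E(u):u\ge1\text{ a.e. on }\Omega\}$,
and extend $\Cp$ to all sets by outer regularity. Then $\Cp$ is subadditive, its
Borel null sets are those of logarithmic capacity zero, and
$\Cp(J)\le C/\log(e/|J|)$ for every arc $J$. For $f\in\DD$, there are open sets of
arbitrarily small capacity outside which the radial limits of $f$ exist and form
a continuous function.
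\item (\cite{TW}.) If $E\subset\T$ is closed and $\log d_E\in L^1$, then there is
an outer function, $C^\infty$ on the closed disc, whose zero set is $E$.
\end{enumerate}

Put $\theta(s)=\min(s,s^2)$ for $s\ge0$ and $\theta(s)=0$ for $s<0$. For a weight
$w$ let
\[
e_w(x)=w(x)^2\int_\T\theta\Big(\log\frac{w(x)}{w(y)}\Big)
\frac{\mathrm{d}y}{|x-y|^2}.
\]
For $s\ge0$, the numbers $(1-e^{-2s})s$ and $\theta(s)$ are comparable. Also
$\theta(s+s')\le4\theta(s)+4\theta(s')$. Together with (F1), these facts give
\begin{equation}\label{energy}
C^{-1}D(O_w)\le\int_\T e_w\le CD(O_w),\qquad
e_{w_0w_1}\le4w_1^2e_{w_0}+4w_0^2e_{w_1}.
\end{equation}
For example, if $E$ is closed and nonempty and $\log d_E\in L^1$, then
\begin{equation}\label{distouter}
O_{d_E}\in\DD,\qquad Z(O_{d_E})=E .
\end{equation}
Indeed, splitting the integral at $|x-y|=d_E(x)/2$ gives
$e_{d_E}\le4+4\int\log(1/d_E)$. Since $d_E$ is continuous, $|O_{d_E}|$ has radial
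limit $d_E$ at every point.

We also need the inequality
\begin{equation}\label{dyadic}
\sum_{I\ne\T\text{ dyadic}}|u_I-u_{\widehat I}|^2\le\mathcal E(u).
\end{equation}
Here two siblings $I',I''$ contribute $\frac12|u_{I'}-u_{I''}|^2$. This is at
most the part of $\mathcal E(u)$ coming from $(I'\times I'')\cup(I''\times I')$,
and these sets are disjoint for different pairs of siblings.

The first lemma carries smallness from very short arcs to longer ones.

\begin{lemma}\label{propagate}
Let $0<\alpha\le1$, $\norm g_\alpha\le2$, $0<t\le1$ and $0<\eps\le t^2$. Let $F$
be a finite union of arcs of length $t$, each of which contains an arc $I$ of
length $\eps$ with $\int_I|g|^2\le2^{-60t/\eps}$. Then
$\int_F|g|^2\le2^{10}t^\alpha$.
\end{lemma}

\begin{proof}
Let $P$ be the Poisson kernel for the radius $1-t$, so that $\int_\T P=1$. For
$|x|\le t$ we have $P(x)\ge t(t+2\pi|x|)^{-2}\ge1/(54t)$. Put
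\[
z_x=(1-t)e^{2\pi ix},\qquad Q=P*|g|^2,\qquad \Gamma(x)=Q(x)-|g(z_x)|^2\ge0 .
\]
We claim that $Q\le2\Gamma+t$ on $F$.

Fix $x\in F$ with $Q(x)>t$. Take one of the given arcs of length $t$ containing
$x$, and let $I$ be its subarc. Write $u=|g|^2/Q(x)$ and $R=t/\eps\ge1/t$. Since
$R^3\le4^R$,
\[
u_I\le\frac{2^{-60R}}{\eps t}\le R^32^{-60R}\le2^{-58R}\le e^{-40R}.
\]
We have $\int P(x-y)u(y)\dd y=1$ and $\log u-u+1\le0$. Hence the subharmonicity
of $\log|g|$ and Jensen's inequality give
\begin{align*}
\log\frac{|g(z_x)|^2}{Q(x)}
&\le\int_\T P(x-y)\big(\log u(y)-u(y)+1\big)\dd y\\
&\le\frac1{54t}\int_I(\log u+1)
\le\frac{1+\log u_I}{54R}\le-\frac{39}{54}<-\log2 .
\end{align*}
Thus $Q(x)\le2\Gamma(x)$, and the claim follows.

By Parseval's identity,
\[
\int_\T\Gamma=\sum_n\big(1-(1-t)^{2n}\big)|\widehat g(n)|^2
\le2t^\alpha\norm g_\alpha^2\le8t^\alpha .
\]
Moreover $P*1_F\ge1/54$ on $F$. Therefore
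$\int_F|g|^2\le54\int_FQ\le54\cdot17\,t^\alpha\le2^{10}t^\alpha$.
\end{proof}

The second lemma erases the downward excursions of $|f|$ away from a family of
arcs. Each arc costs one boundary term, whose width is set by the mass of
$\log^+(1/|f|)$ on that arc.

\begin{lemma}\label{erase}
Let $f\in\DD$ be outer. Let $\{J_i\}$ be a countable family of arcs outside whose
union $|f|$ is essentially bounded away from zero, and let $M,\rho_i>0$ satisfy
$\int_{J_i}\log^+(1/|f|)\le M\rho_i$. Let $w_0\le1$ be a weight with
$O_{w_0}\in\DD$ and
\[
B:=\sum_i\int_\T\frac{\rho_i\,w_0(x)^2}{(\rho_i+\dist(x,J_i))^2}\dd x<\infty .
\]
Then there is a weight $w_1\le1$ such that $O_{w_0w_1}\in[f]$ and
\begin{gather*}
\int_\T\log\frac1{w_1}\le(M+2)\sum_i\rho_i,\\
D(O_{w_0w_1})\le C\big(D(O_{w_0})+D(f)+(M+1)B\big).
\end{gather*}
\end{lemma}

\begin{proof}
Define
\[
v=\min(|f|,1),\quad b_i=\min\big(1,\dist(\cdot,J_i)/\rho_i\big),\quad
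v_i=\max(v,b_i),\quad w_1=\inf_iv_i,
\]
with $w_1=1$ if there are no arcs. Then $v\le w_1\le1$, and $w_1=v$ on
$\bigcup_iJ_i$. The first estimate follows from
$\log(1/w_1)\le\sum_i\log(1/v_i)$ and
\[
\int_\T\log\frac1{v_i}\le\int_{J_i}\log\frac1v
+2\int_0^{\rho_i}\log\frac{\rho_i}s\dd s\le(M+2)\rho_i .
\]

\textbf{Step 1}. We show that for a.e. $x$,
\begin{equation}\label{pointwise}
e_{w_1}(x)\le e_v(x)+C(M+1)\sum_i\frac{\rho_i}{(\rho_i+\dist(x,J_i))^2}.
\end{equation}
If $w_1(x)=v(x)$, then $e_{w_1}(x)\le e_v(x)$ because $w_1\ge v$. Otherwise
$0<w_1(x)\le b_i(x)$ for every $i$, and so
\[
e_{w_1}(x)\le\sum_ib_i(x)^2\int_\T\theta\Big(\log\frac{b_i(x)}{v_i(y)}\Big)
\frac{\mathrm{d}y}{|x-y|^2}.
\]
Fix $i$, and put $d=\dist(x,J_i)>0$ and $m=\min(d,\rho_i)$. The integral over
$J_i$ is at most $d^{-2}\int_{J_i}\log(1/v)\le M\rho_i/d^2$. A point $y$ at
distance $s>0$ from $J_i$ contributes only if $s<m$. In that case
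$b_i(x)/v_i(y)\le m/s$ and $|x-y|\ge d-s\ge d(1-s/m)$. So the rest of the
integral is at most
\[
\frac2{d^2}\int_0^m\frac{\log^2(m/s)}{(1-s/m)^2}\dd s\le\frac{C\rho_i}{d^2}.
\]
Multiplying by $b_i(x)^2=\min(1,d/\rho_i)^2$ gives \eqref{pointwise}.

\textbf{Step 2}. Clearly $e_v\le e_{|f|}$. Hence \eqref{energy} and
\eqref{pointwise} give the bound on $D(O_{w_0w_1})$. On $\bigcup_iJ_i$ we have
$w_0w_1\le|f|$, and elsewhere $|f|$ is bounded below. Thus $w_0w_1\le c|f|$ a.e.
for some $c$. Since $f$ is outer, $|O_{w_0w_1}|\le c|f|$ in the disc, and (F2)
shows that $O_{w_0w_1}\in[f]$.
\end{proof}

\section{Proof of Theorem \ref{counter}}\label{seccounter}

Our zero sets are defined by restricting binary digits. Let
$S\subset\{1,2,\dots\}$ have infinite complement, and consider the compact set
\[
E=\Big\{\sum_{k\in S}\xi_k2^{-k}:\xi_k\in\{0,1\}\Big\}.
\]
Let $\cA_n$ be the family of dyadic arcs of generation $n$ whose left endpoints
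have the form $\sum_{k\in S,\,k\le n}\xi_k2^{-k}$. Write $T_n$ for their number
and $E_n$ for their union. Then $E\subset E_n$, and $d_E\le2^{-n}$ on $E_n$. If
$n\in S$, then $E_n=E_{n-1}$. If $n\notin S$, then $T_n=T_{n-1}$ and
$|E_n|=|E_{n-1}|/2$.

Let $J$ be a dyadic arc of generation $n$, and let $m\ge n$. Each dyadic arc of
generation $n$ contains at most $T_m/T_n$ members of $\cA_m$. Hence
$J\cap\{d_E\le2^{-m}\}$ has length at most $C|J||E_m|/|E_n|$. Summing over $m$,
we get
\begin{equation}\label{mass}
\int_J\log\frac1{d_E}\le C2^{-n}(n+X_n),\qquad
X_n:=\sum_{m\ge n}\frac{|E_m|}{|E_n|}.
\end{equation}

Now we choose $S$. Let $a_1=1$. Given $a_j$, take an integer $c_j\ge2a_j$ so
large that
\begin{equation}\label{small}
2^{a_j}\big(h(2^{-c_j})+1/c_j\big)\le1/j,
\end{equation}
and put
\[
R_j=2^{c_j-a_j},\qquad a_{j+1}=c_j+jR_j .
\]
Let $S$ consist of the integers in $\bigcup_j(c_j,a_{j+1}]$. Each arc of
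$\cA_{a_j}$ then contains exactly one arc of $\cA_{c_j}$, and
$E_{c_j}=E_{a_{j+1}}$.

The set $E$ is covered by at most $2^{a_j}$ arcs of length $2^{-c_j}$. By
\eqref{small} and (F3), it has capacity zero and Hausdorff $h$-measure zero.
Moreover,
\[
\sum_{a_j\le m\le a_{j+1}}|E_m|\le2|E_{a_j}|+jR_j|E_{c_j}|
=(2+j)|E_{a_j}|\le(2+j)2^{1-j}.
\]
So $X_0<\infty$, and $\log d_E\in L^1$ by \eqref{mass}. By (F4), there is an outer
function $f$, smooth on the closed disc, with $Z(f)=E$.

Fix $\alpha\in(0,1]$ and put $j_0=\lceil120/\alpha\rceil$. Let $g$ be a polynomial
multiple of $f$ with $\norm g_\alpha\le2$. We claim that
\begin{equation}\label{induct}
\int_{E_{a_j}}|g|^2\le2^{-\alpha a_j/2}\qquad\text{for all }j\ge j_0 .
\end{equation}
Since $g$ is Lipschitz and vanishes on $E$, we have $|g|\le L2^{-a_j}$ on
$E_{a_j}$, with $L$ depending on $g$. Hence \eqref{induct} holds for all large
$j$, and we argue by downward induction. Suppose that it holds for $j+1$, where
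$j\ge j_0$. Then
\begin{equation}\label{tiny}
\int_{E_{c_j}}|g|^2\le2^{-\alpha jR_j/2}\le2^{-60R_j}.
\end{equation}
Apply Lemma \ref{propagate} with $t=2^{-a_j}$, $\eps=2^{-c_j}$ and $F=E_{a_j}$.
As $\alpha a_j\ge\alpha j\ge120$, we obtain
\[
\int_{E_{a_j}}|g|^2\le2^{10-\alpha a_j}\le2^{-\alpha a_j/2}.
\]
This proves \eqref{induct}.

Consequently \eqref{tiny} holds for $j=j_0$, an index that does not depend on
$g$. If polynomial multiples of $f$ converged to $1$ in $\DD_\alpha$, their norms
would eventually be at most $2$, and they would converge in $L^2(\T)$. We would
then have
\[
2^{-c_{j_0}}\le|E_{c_{j_0}}|\le2^{-60R_{j_0}},
\]
which is false because $R_j\ge2^{c_j/2}\ge c_j/2$. Hence $f$ is not cyclic in
$\DD_\alpha$, and Theorem \ref{counter} is proved.

\begin{remark}\label{samezeros}
By \cite{BC}, there is a cyclic $f_1\in\DD$ that is continuous on the closed disc
and vanishes on $E$. The outer function $ff_1\in\DD$ has the same zero set as
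$f_1$. It lies in $[f]$ by (F2), so it is not cyclic. Thus no condition on the
zero set alone characterizes the cyclic outer functions.
\end{remark}

\section{Proof of the `only if' part of Theorem \ref{sharp}}\label{seconlyif}

Suppose that $\omega$ is not $O(t^\gamma)$ for any $\gamma>0$. By monotonicity,
for each $\gamma>0$ there are infinitely many integers $c$ with
$\omega(2^{-c})\ge2^{-\gamma c}$. The mass allowed on an arc of length $2^{-c}$
may now be too small for Lemma \ref{propagate} to reach the previous stage of the
construction. We bridge the remaining scales with a few generations of a Cantor
set.

Let $a_1=1$ and $1\notin S$. Given $a=a_j$, put $\gamma=2^{-a-j-1}$. Choose an
integer $c=c_j$ with $\omega(2^{-c})\ge2^{-\gamma c}$, so large that
$r=\lceil\gamma c\rceil$ and $k=\lceil\log_2r\rceil$ satisfy
$a+2k\le r\le2\gamma c$. In particular,
\begin{equation}\label{choice}
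2r\le c,\qquad 2^{-r}\le\omega(2^{-c}).
\end{equation}
Set $R=R_j=2^{c-r}$ and $a_{j+1}=c+120R$, and let
\[
S\cap(a_j,a_{j+1}]=\{a+2,a+4,\dots,a+2k\}\cup\{c+1,c+2,\dots,a_{j+1}\}.
\]
We use the notation of Section \ref{seccounter} for this $S$, and omit the index
$j$ when it is fixed. Since $T_c\le2^{a+k}\le2^{a+1}r\le2^{1-j}c$, (F3) shows
that $\Cp(E)=0$.

\begin{lemma}
The function $f=O_{d_E}$ is well defined and belongs to $\cO_\omega$.
\end{lemma}

\begin{proof}
Between $a$ and $c$, the length $|E_m|$ is halved at least at every second step.
Hence, for $a\le n\le c$,
\[
\sum_{m=n}^{c}|E_m|\le4|E_n|,\qquad
\sum_{m=c+1}^{a_{j+1}}|E_m|=120R|E_c|=120|E_r| .
\]
Since $|E_{a_{j+1}}|\le|E_{a_j}|/2$, it follows that $X_{a_j}\le C$ for all $j$.
For $a\le n\le c$ we then get $X_n\le C(1+|E_r|/|E_n|)\le C(1+2^{n-r})$, so by
\eqref{choice},
\[
2^{-n}X_n\le C(2^{-n}+2^{-r})\le C\omega(2^{-n}).
\]
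For $c\le n\le a_{j+1}$ we have $X_n\le CR$. By \eqref{choice} and the
monotonicity of $\omega(t)/t$,
\[
2^{-n}X_n\le C2^{-n}2^c\omega(2^{-c})\le C\omega(2^{-n}).
\]
Finally $X_0\le C$ and $n2^{-n}\le C\omega(2^{-n})$. Thus \eqref{mass} gives
$\int_J\log(1/d_E)\le C\omega(|J|)$ for all dyadic arcs $J$. Any arc is covered by
three dyadic arcs that are no longer than it, so the same bound holds for all
arcs. The lemma now follows from \eqref{distouter}.
\end{proof}

We have $Z(f)=E$, and it remains to show that $f$ is not cyclic. Let $g$ be a
polynomial multiple of $f$ with $\norm g_1\le2$. Since $|g|\le Ld_E$ a.e. for some
$L$, the inequality
\begin{equation}\label{induct2}
\int_{E_{a_j}}|g|^2\le2^{-a_j/2}
\end{equation}
holds for all large $j$. Suppose that it holds for $j+1$. Then
$\int_{E_c}|g|^2\le2^{-60R}$. Lemma \ref{propagate}, with $t=2^{-r}$ and
$\eps=2^{-c}$, gives
\begin{equation}\label{levelr}
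\sum_{I\in\cA_r}|g_I|^2\le2^r\int_{E_r}|g|^2\le2^{10}.
\end{equation}

Fix $K\in\cA_a$ and write $\Delta_J=|g_J-g_{\widehat J}|$. For each $I\in\cA_r$
contained in $K$, we have $|g_K|\le|g_I|+\sum_{I\subset J\subsetneq K}\Delta_J$.
Averaging over these $I$ gives
\[
|g_K|\le\frac{T_a}{T_r}\sum_{I\in\cA_r,\,I\subset K}|g_I|
+\sum_{n=a+1}^r\frac{T_a}{T_n}\sum_{J\in\cA_n,\,J\subset K}\Delta_J .
\]
The sum of the squares of all the coefficients on the right is
\[
\frac{T_a}{T_r}+\sum_{n=a+1}^r\frac{T_a}{T_n}\le1+3+r2^{-k}\le5 .
\]
By the Cauchy--Schwarz inequality, \eqref{levelr} and \eqref{dyadic},
\[
\sum_{K\in\cA_a}|g_K|^2\le5\big(2^{10}+\mathcal E(g)\big).
\]
The mean of $|g-g_K|^2$ over $K$ is at most the part of $\mathcal E(g)$ coming
from $K\times K$. Since $\mathcal E(g)\le C$ by (F1), we conclude that
$\int_{E_a}|g|^2\le C2^{-a}$. This implies \eqref{induct2} for $j$, provided that
$j\ge j_0$ for a suitable absolute constant $j_0$.

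By downward induction, \eqref{induct2} holds for all $j\ge j_0$. The constant $1$
violates it for $j=j_0+1$, because
\[
|E_{a_{j_0+1}}|\ge2^{-c_{j_0}}>2^{-60R_{j_0}}\ge2^{-a_{j_0+1}/2}.
\]
As in Section \ref{seccounter}, it follows that $1\notin[f]$. This proves the
`only if' part.

\section{Proof of the `if' part of Theorem \ref{sharp}}\label{secif}

To apply Lemma \ref{erase}, we need a weight $w_0$ that is close to $1$ and makes
the boundary terms summable. We construct it on the dyadic tree. A family of
numbers $\delta_I\in[0,1/8]$, indexed by the dyadic arcs, determines
\[
\chi_I=\prod_{K\supsetneq I}(1-\delta_K),\qquad
N(\delta)=\sum_I\delta_I^2\chi_I^2,
\]
where $K$ runs over dyadic arcs. Since $8/7\le2^{1/4}$,
\begin{equation}\label{chilower}
\chi_I\ge|I|^{1/4}.
\end{equation}
This slow decay allows us to pass from $\chi$ to an outer function with
controlled energy.

\begin{lemma}\label{treeouter}
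If $N(\delta)<\infty$, then there is a weight $w_0\le1$ with
$\int_\T\log(1/w_0)\le CN(\delta)^{1/2}$ and $D(O_{w_0})\le CN(\delta)$, such that
for every $x$ and every dyadic arc $I$,
\begin{equation}\label{wbound}
w_0(x)\le\chi_I\Big(1+\frac{\dist(x,I)}{|I|}\Big)^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Put
\[
\psi_I=\min\Big\{1,\Big(2-\frac{\dist(\cdot,I)}{|I|}\Big)^+\Big\},\qquad
u=\sum_I\psi_I\log\frac1{1-\delta_I},\qquad w_0=e^{-u}.
\]
If $K\supsetneq I$ and $|K|\ge\dist(x,I)$, then $\psi_K(x)=1$. There are at most
$\log_2(1+\dist(x,I)/|I|)$ other arcs $K\supsetneq I$, and each has
$(1-\delta_K)^{-1}\le2^{1/4}$. This proves \eqref{wbound}.

Write $\beta_I=\delta_I\chi_I$. Since $\log\frac1{1-\delta_I}\le2\delta_I$,
\eqref{chilower} gives
\[
\int_\T u\le10\sum_I\beta_I|I|^{3/4}
\le10N(\delta)^{1/2}\Big(\sum_{n\ge0}2^{-n/2}\Big)^{1/2}.
\]

Let $0<|s|\le1/2$. If $\psi_I(x+s)\ne\psi_I(x)$, then $\dist(x,I)\le2|I|+|s|$. So
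\eqref{wbound} yields, for a.e. $x$,
\[
w_0(x)|u(x+s)-u(x)|
\le2\sum_I\beta_I\Big(3+\frac{|s|}{|I|}\Big)^{1/4}|\psi_I(x+s)-\psi_I(x)| .
\]
In each generation at most ten terms are nonzero at a given $x$, and
\[
\norm{\psi_I(\cdot+s)-\psi_I}_{L^2}\le C|I|^{1/2}\min(1,|s|/|I|).
\]
With $A_n^2=\sum_{n(I)=n}\beta_I^2$ and $\tau(t)=\min(t,1/t)^{1/4}$, we get
\[
\norm{w_0\,(u(\cdot+s)-u)}_{L^2}^2
\le C|s|\Big(\sum_nA_n\tau(2^n|s|)\Big)^2
\le C|s|\sum_nA_n^2\tau(2^n|s|).
\]
Divide by $s^2$ and integrate in $s$. As $\theta(t)\le t^2$, this gives
$\int e_{w_0}\le C\sum_nA_n^2=CN(\delta)$. Now apply \eqref{energy}.
\end{proof}

\begin{lemma}\label{cover}
Let $0<\gamma<1$ and let $\Omega\subset\T$ be open. There are dyadic arcs $J_i$
covering $\Omega$, dyadic arcs $J_i^*\supset J_i$ with $|J_i^*|\ge|J_i|^\gamma$,
and numbers $\delta_I\in[0,1/8]$ such that
\[
N(\delta)+\sum_i\chi_{J_i^*}^2\le C_\gamma\Cp(\Omega),
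\]
where $C_\gamma$ depends only on $\gamma$.
\end{lemma}

\begin{proof}
We first stop the equilibrium potential of $\Omega$ on the tree while it still
varies slowly, and then add a linear cut-off above each stopping arc.

\textbf{Step 1}. For a dyadic arc $I$ define
\[
\kappa_I=\inf\Big\{\sum_{K\subset I}\lambda_K^2:\ \lambda_K\ge0,\
\sum_{x\in K\subset I}\lambda_K\ge1\text{ for all }x\in\Omega\cap I\Big\}.
\]
If $u\ge1$ a.e. on $\Omega$, then $\lambda_\T=|u_\T|$ and
$\lambda_K=|u_K-u_{\widehat K}|$ are admissible for $I=\T$. So
$\kappa_\T\le\Cp(\Omega)$ by \eqref{dyadic}. If $I\subset\Omega$, integrating the
constraint gives $\sum\lambda_K|K|\ge|I|$, and then $\kappa_I\ge1/2$ by the
Cauchy--Schwarz inequality. If $I',I''$ are the children of $I$ and
$s=\kappa_{I'}+\kappa_{I''}$, then
\[
\kappa_I=\min_{0\le\lambda\le1}\big(\lambda^2+(1-\lambda)^2s\big)=\frac s{1+s}.
\]
With $\sigma_I=\prod_{K\supsetneq I}(1-\kappa_K)$, this implies
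\begin{equation}\label{flow}
\sigma_I^2\kappa_I=\sigma_I^2\kappa_I^2
+\sigma_{I'}^2\kappa_{I'}+\sigma_{I''}^2\kappa_{I''}.
\end{equation}

Let $J_i$ be the maximal dyadic arcs $J$ with $\kappa_J\ge1/(n(J)+8)$, and put
$n_i=n(J_i)$. These arcs cover $\Omega$, since $\Omega$ is open. Let $\cT$ be the
family of dyadic arcs contained in no $J_i$. Iterating \eqref{flow} from $\T$
through $\cT$ gives
\begin{equation}\label{stopped}
\sum_{I\in\cT}\sigma_I^2\kappa_I^2+\sum_i\frac{\sigma_{J_i}^2}{n_i+8}
\le\kappa_\T\le\Cp(\Omega).
\end{equation}

\textbf{Step 2}. Fix $i$ and put $m=\lfloor\gamma n_i/2\rfloor$. For $k\le n_i$,
let $K_k$ be the dyadic arc of generation $k$ containing $J_i$. Set
$J_i^*=K_{2m}$, so that $|J_i^*|\ge|J_i|^\gamma$. By the maximality of $J_i$,
\begin{equation}\label{slow}
\frac{\sigma_{J_i}}{\sigma_{K_m}}\ge\prod_{k=m}^{n_i-1}\frac{k+7}{k+8}
=\frac{m+7}{n_i+7}\ge\frac\gamma2 .
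\end{equation}
Put $\delta^i_{K_k}=1/(2m+7-k)$ for $m\le k<2m$, and $\delta^i_I=0$ for all other
arcs $I$. Having done this for each $i$, define
\[
\delta_I=\max\big\{\kappa_I1_{\cT}(I),\ \sup_i\delta^i_I\big\}\in[0,1/8].
\]

We have $\chi_I\le\sigma_I$ whenever $I\in\cT$ or $I$ is one of the $J_i$. For
fixed $i$ and $m\le k\le2m$, a telescoping product and \eqref{slow} give
\[
\chi_{K_k}\le\sigma_{K_m}\prod_{l=m}^{k-1}(1-\delta^i_{K_l})
\le\frac2\gamma\,\sigma_{J_i}\frac{2m+7-k}{m+7}.
\]
Hence
\[
\sum_I(\delta^i_I\chi_I)^2+\chi_{J_i^*}^2
\le\frac4{\gamma^2}\,\sigma_{J_i}^2\frac{m+49}{(m+7)^2}
\le C_\gamma\frac{\sigma_{J_i}^2}{n_i+8}.
\]
Since $\delta_I^2\le\kappa_I^21_{\cT}(I)+\sum_i(\delta^i_I)^2$, the lemma follows
from \eqref{stopped}.
\end{proof}

We can now prove the `if' part. Let $f\in\DD$ be outer with $\Cp(Z(f))=0$, and
suppose that for some $M$ and some $\gamma\in(0,1)$,
\[
\int_J\log^+\frac1{|f|}\le M|J|^\gamma\qquad\text{for all arcs }J.
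\]
Let $0<\eta<1$. By (F3), there is an open set $\Omega\supset Z(f)$ with
$\Cp(\Omega)<\eta$, outside which the radial limits of $f$ exist and are
continuous. Then $|f|$ is bounded away from zero on the compact set
$\T\setminus\Omega$.

Take $J_i$, $J_i^*$ and $\delta$ from Lemma \ref{cover}, take $w_0$ from
Lemma \ref{treeouter}, and put $\rho_i=|J_i^*|$. Then
$\int_{J_i}\log^+(1/|f|)\le M\rho_i$. By \eqref{wbound} with $I=J_i^*$, the
quantity $B$ in Lemma \ref{erase} satisfies
\[
B\le\sum_i\frac{\chi_{J_i^*}^2}{\rho_i}
\int_\T\Big(1+\frac{\dist(x,J_i)}{\rho_i}\Big)^{-3/2}\dd x
\le5\sum_i\chi_{J_i^*}^2\le5C_\gamma\eta .
\]
By \eqref{chilower}, we also have
$\sum_i\rho_i\le\sum_i\chi_{J_i^*}^2\le C_\gamma\eta$.

Lemma \ref{erase} therefore provides functions $g_\eta=O_{w_0w_1}\in[f]$ with
$|g_\eta|\le1$, $\sup_\eta D(g_\eta)<\infty$ and
\[
g_\eta(0)=\exp\int_\T\log(w_0w_1)\longrightarrow1\qquad\text{as }\eta\to0 .
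\]
Since $\norm{g_\eta-1}_{L^2}^2\le2-2g_\eta(0)$, the functions $g_\eta$ converge to
$1$ in $H^2$. Being bounded in $\DD$, they converge weakly in $\DD$. The subspace
$[f]$ is weakly closed, so $1\in[f]$. This completes the proof of
Theorem \ref{sharp}.

\section{Proof of Theorem \ref{sets}}\label{secsets}

By \eqref{distouter}, H\"older's inequality and Section \ref{secif}, the function
$O_{d_E}$ is cyclic. It therefore suffices to show that $O_{d_E}\in[f]$. This
inclusion is known from \cite{EKR09}, and Lemma \ref{erase} gives a short proof.

For small $t>0$, let $J_i$ be the components of $\{d_E<t\}$, and put
\[
\rho_i=|J_i|+\int_{J_i}\log^+\frac1{|f|},\qquad w_0=d_E,\qquad M=1 .
\]
Each $J_i$ meets $E$, so $d_E\le\rho_i+\dist(\cdot,J_i)$, and hence
$B\le\sum_i\rho_i$. Since $|E|=0$, this sum tends to zero with $t$.
Lemma \ref{erase} gives functions $O_{d_E}O_{w_1}\in[f]$ that stay bounded in
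$\DD$, with $w_1\le1$ and $O_{w_1}(0)\to1$. As above, they converge weakly to
$O_{d_E}$. Thus $f$ is cyclic.

Finally, the set $E$ and the function $f$ of Section \ref{seccounter} satisfy all
the hypotheses with $p=1$, and that function is not cyclic. This proves the last
assertion.

\end{document}
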